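\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{subsection}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\opH}{\operatorname{H}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title[Kostant's Theorem below the Coxeter number]{Cohomology of quantum groups and Frobenius kernels: Kostant's Theorem below the Coxeter number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the cohomology of the first Frobenius kernel of a maximal unipotent subgroup of a simple algebraic group, in every degree and weight, for all root systems and all primes. The same formulas hold for the corresponding part of the small quantum group. They replace Kostant's formula below the Coxeter number, where that formula is false. For $SL_n$ in characteristic two we also determine the ring structure. This proves May's conjecture of 1964 on the generators of the $E_2$-term of his spectral sequence for the Steenrod algebra, and Lin's conjecture that this $E_2$-term has no nonzero nilpotent elements.
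\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Let $G$ be a simple algebraic group with Weyl group $W$ and Coxeter number $h$, let $B=TU$ be the negative Borel subgroup, and let $\fu$ be the Lie algebra of $U$. Over $\C$, Kostant's Theorem \cite{Ko} says that $\opH^j(\fu,L(\lambda)^*)$ is the sum of the weights $-w\cdot\lambda$ with $w\in W$ of length $j$. The formula persists in characteristic $l$, and for the De Concini--Kac algebra $\cU_\zeta(\fu)$ at an $l$th root of unity, if $l\ge h-1$ and $\lambda$ is in the lowest alcove \cite{FP,PT,UGA1,UGA2}. It fails for $\lambda=0$ whenever $l<h-1$ \cite{UGA1,UGA2}.

A principal use of the formula is to compute the cohomology of the Frobenius kernels $U_1$ and $B_1$ and of their quantum analogs, which has been done for $l>h$ \cite{AJ,FP,GK,DNN}. For smaller $l$, Bendel, Nakano, Parshall and Pillen \cite{BNPP} treated the whole small quantum group by a method that bypasses the Borel subalgebra. In small characteristic, calculations valid in all types have reached degree three \cite{BNP}, and the cohomology of $B_1$ is recorded as an open problem in \cite[\S2.5]{Be}.

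In this paper we solve that problem additively, with no condition on the prime. The coefficients may be $L(\lambda)^*$ for any $\lambda$ which is minimal among the dominant weights in its linkage class. This includes $\lambda=0$ and the weights in the lowest alcove. We prove that each weight occurs in $\opH^\bullet(U_1,L(\lambda)^*)$ in degrees of only one parity (Theorem \ref{T:parity}), and that
$$\ch \opH^\bullet(U_1,L(\lambda)^*)=\frac{\sum_{w\in W}(-1)^{\ell_\lambda(w)}e^{-w\cdot\lambda}}{\prod_{\beta>0}(1-e^{l\beta})}.$$
Here $\ell_\lambda(w)$ counts the inversions $\beta$ of $w$ such that $l$ divides $\langle\lambda+\rho,\beta^\vee\rangle$. A four-term recursion then separates the degrees (Theorem \ref{T:Kostant}). The proofs apply equally to the small quantum group $u_\zeta(\fu)$. As a consequence we show that the failure of Kostant's formula is drastic. For $\mathfrak{sl}_n$ and odd $l$, the cohomology of $\cU_\zeta(\fu)$ has dimension at least $2^{n(n-l)/2l}$, whereas Kostant's formula predicts $n!$ (Theorem \ref{T:lower}).

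\subsection{} For $SL_n$ in characteristic two, $\opH^\bullet(U_1,\F_2)$ is the cohomology of
$$\cR_n=\F_2[x_{ij}:1\le i<j\le n],\qquad dx_{ij}=\sum_{i<m<j}x_{im}x_{mj}.$$
Its limit as $n\to\infty$ is the $E_2$-term of the May spectral sequence, which converges to the cohomology of the mod $2$ Steenrod algebra. May \cite{May1} found a family of indecomposable classes and conjectured that they generate this ring. Lin \cite{Lin} wrote May's classes as determinants, conjectured that the ring has no nonzero nilpotents, and verified these statements in a subalgebra by computation. We prove both conjectures (Theorems \ref{T:May} and \ref{T:reduced}) and give a combinatorial basis of the ring (Theorem \ref{T:basis}). It follows that the ring is an explicit algebra of functions on the variety of triangular matrices of square zero.

Our results have the following limits. The cohomology of $\cU_\zeta(\fu)$ and the ordinary Lie algebra cohomology are bounded here, not computed. Products are determined only for $SL_n$ in characteristic two. We do not derive the list of defining relations conjectured in \cite{Lin}.

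\subsection{} Section \ref{S:prelim} fixes notation and recalls the representation theory in rank one. Parity is proved in Section \ref{S:parity} and converted into character formulas in Section \ref{S:Kostant}. Section \ref{S:lower} treats enveloping algebras. Sections \ref{S:May} and \ref{S:basis} are devoted to characteristic two.

Several ideas come from earlier work. Reduction to minimal parabolic subgroups follows Demazure \cite{Dem}. The use of parity to compute Ext groups for $G_1T$ is due to Cline, Parshall and Scott \cite{CPS}, who worked with regular weights under the hypothesis of Lusztig's character formula. Our recursion is of the same kind as the functional equations of Chinta and Gunnells \cite{CG}. Sawin and Whitehead \cite{SW} have connected such equations with the cohomology of small quantum groups in characteristic zero by means of perverse sheaves, and we claim no priority for the quantum case with trivial coefficients. The involution used in Section \ref{S:lower} is adapted from Walker \cite{Wa}.

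\section{Frobenius Kernels and Quantum Groups}\label{S:prelim}

\subsection{} Let $\Phi$ be an irreducible root system with positive roots $\Phi^+$, weight lattice $X$, dominant weights $X^+$ and fundamental weights $\varpi_\alpha$. Write $w\cdot\mu=w(\mu+\rho)-\rho$, and let $\hgt$ be the height function on $\Z\Phi$. Fix an integer $l>1$, and put $W_l=W\ltimes l\Z\Phi$. For $\mu\in X$ set
$$\Phi_\mu^+=\{\beta\in\Phi^+: l\mid\langle\mu+\rho,\beta^\vee\rangle\},\qquad \delta(\mu)=\sum_{\beta\in\Phi^+}\Big\lfloor\frac{\langle\mu+\rho,\beta^\vee\rangle}{l}\Big\rfloor .$$
With $n_\beta=\langle\mu+\rho,\beta^\vee\rangle$, the definition gives
\begin{align}
\delta(\mu+l\xi)-\delta(\mu)&=2\hgt\xi\qquad(\xi\in\Z\Phi),\label{E:d1}\\
\delta(\mu)-\delta(w\cdot\mu)&=\sum_{\beta>0,\ w\beta<0}\big(\lfloor n_\beta/l\rfloor-\lfloor -n_\beta/l\rfloor\big)\qquad(w\in W).\label{E:d2}
\end{align}
A summand in \eqref{E:d2} is even exactly when $\beta\in\Phi_\mu^+$.

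\subsection{} We treat two cases at once. In the \emph{modular case}, $k$ is algebraically closed of characteristic $l=p$, and $G$ is the simply connected group with root system $\Phi$. The prime $p$ is arbitrary. A subscript $1$ denotes the first Frobenius kernel.

In the \emph{quantum case}, $k=\C$ and $\zeta$ is a primitive $l$th root of unity, where $l$ is odd, and prime to $3$ in type $G_2$. A module for $G$, $B$ or a parabolic subgroup $P$ means an integrable type 1 module for Lusztig's algebra $U_\zeta(\mathfrak g)$, $U_\zeta(\mathfrak b)$ or $U_\zeta(\mathfrak p)$. The symbols $G_1,P_1,B_1,U_1$ stand for $u_\zeta(\mathfrak g),u_\zeta(\mathfrak p),u_\zeta(\mathfrak b),u_\zeta(\fu)$. The quotients $P/P_1$ and $B/B_1$ are the corresponding complex algebraic groups.

In both cases we regard the weights of a $B/B_1$-module as elements of $lX$. The standard facts recalled in this section can be found in \cite[I.6, II.6, II.9]{Jan}, and for quantum groups in \cite{APW}, \cite[Chapter 2]{BNPP} and \cite[Chapter H]{Jan}.

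Call $\lambda\in X^+$ \emph{minimal} if $W_l\cdot\lambda$ contains no dominant weight $\mu<\lambda$. The zero weight and the minuscule weights are minimal for every $l$. Fix a minimal weight $\lambda$ and put $V=L(\lambda)$. By the linkage principle, $\ch V$ is given by Weyl's formula. Define
$$E^j(\mu)=\opH^j(U_1,V^*)_{-\mu}.$$
Then $\Ext^j_{B_1}(V,\mu)$ is a finite dimensional $B/B_1$-module, and its weight space of weight $l\xi$ is $E^j(\mu-l\xi)$.

\begin{lem}\label{L:start}
If $E^j(\mu)\neq0$, then $\mu\le\lambda$ and $\mu\in W_l\cdot\lambda$. If in addition $\mu$ is dominant, then $\mu=\lambda$, $j=0$ and $\dim E^j(\mu)=1$.
\end{lem}

\begin{proof} The weights of the normalized bar complex lie in $-\lambda+\N\Phi^+$, and $-\lambda$ occurs once, in degree zero. Moreover $E^j(\mu)\cong\Ext^j_{G_1T}(V,\ind_{B_1T}^{G_1T}\mu)$, so linkage for $G_1T$ gives $\mu\in W_l\cdot\lambda$. The last statement follows from the minimality of $\lambda$.
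\end{proof}

\subsection{}\label{SS:rankone} Fix a simple root $\alpha$, and let $P\supset B$ be its minimal parabolic subgroup. For $\mu\in X$ write
$$\langle\mu,\alpha^\vee\rangle=rl+b,\qquad r\in\Z,\quad 0\le b<l.$$
Let $S(\mu)$ be the simple $P_1B$-module of highest weight $\mu$. It has dimension $b+1$, and $S(\mu)=L\otimes rl\varpi_\alpha$, where $L$ is the simple $P$-module of highest weight $\mu-rl\varpi_\alpha$. The $l$-dimensional module $Z(\mu)=\ind_B^{P_1B}\mu$ equals $S(\mu)$ if $b=l-1$. Otherwise there is an exact sequence of $P_1B$-modules
\begin{equation}\label{E:baby}
0\to S(\mu)\to Z(\mu)\to S(\mu-(b+1)\alpha)\to0 .
\end{equation}
Induction from $B_1$ to $P_1$ is exact. Hence restriction followed by evaluation is an isomorphism of $B/B_1$-modules
\begin{equation}\label{E:Shapiro}
\Ext^j_{P_1}(V,Z(\mu))\cong\Ext^j_{B_1}(V,\mu).
\end{equation}

\section{Parity}\label{S:parity}

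\subsection{} Keep the notation of Section \ref{SS:rankone}. Let $Q^j(\mu)$ be the zero weight space of the $B/B_1$-module $\Ext^j_{P_1}(V,S(\mu))$.

\begin{lem}\label{L:sl2} Let $r=\lfloor\langle\mu,\alpha^\vee\rangle/l\rfloor$.
\begin{itemize}
\item[(a)] $\dim Q^j(\mu)=\dim Q^j(\mu-rl\alpha)$.
\item[(b)] If $r<0$, then $Q^j(\mu)$ contains no nonzero $U$-invariant vector.
\end{itemize}
\end{lem}

\begin{proof} The space $M=\Ext^j_{P_1}(V,L)$ is a finite dimensional $P/P_1$-module, and $\Ext^j_{P_1}(V,S(\mu))=M\otimes rl\varpi_\alpha$. Thus $Q^j(\mu)$ is the weight space of $M$ of weight $-rl\varpi_\alpha$. Similarly $Q^j(\mu-rl\alpha)$ is the weight space of weight $-rl\varpi_\alpha+rl\alpha$. These weights are exchanged by $s_\alpha$, which gives (a). In a finite dimensional $SL_2$-module, a vector of positive weight cannot be fixed by the negative root subgroup. This gives (b).
\end{proof}

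Suppose that $b\ne l-1$. Then $\mu$ is the member $\mu_r$ of a unique sequence $(\mu_i)_{i\in\Z}$ such that
$$\langle\mu_i,\alpha^\vee\rangle=il+b_i,\quad 0\le b_i\le l-2,\qquad \mu_{i-1}=\mu_i-(b_i+1)\alpha .$$
We have $b_{i-1}=l-2-b_i$. Hence $\mu_{i-2}=\mu_i-l\alpha$ and $\mu_{-i}=\mu_i-il\alpha$. Since $\mu_{i-1}=s_\alpha\cdot\mu_i+il\alpha$, formulas \eqref{E:d1} and \eqref{E:d2} give $\delta(\mu_{i-1})=\delta(\mu_i)-1$. From \eqref{E:baby} and \eqref{E:Shapiro} we obtain exact sequences
\begin{equation}\label{E:LES}
E^{j-1}(\mu_i)\to Q^{j-1}(\mu_{i-1})\to Q^j(\mu_i)\to E^j(\mu_i)\to Q^j(\mu_{i-1}).
\end{equation}
Each arrow is the restriction of a $B$-module homomorphism to zero weight spaces. By Lemma \ref{L:sl2}(a),
\begin{equation}\label{E:sym}
\dim Q^j(\mu_i)=\dim Q^j(\mu_{-i}).
\end{equation}

\subsection{} Call a pair $(j,\mu)$ \emph{odd} if $j+\delta(\lambda)+\delta(\mu)$ is odd. Note that $(j,\mu_i)$ is odd if and only if $(j-1,\mu_{i-1})$ is odd.

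\begin{thm}\label{T:parity}
Let $\lambda$ be minimal. If $\opH^j(U_1,L(\lambda)^*)_{-\mu}\neq0$, then
$$j\equiv\delta(\lambda)-\delta(\mu)\pmod 2.$$
\end{thm}

\begin{proof} Suppose that $E^j(\mu)\ne0$ for some odd pair $(j,\mu)$. By Lemma \ref{L:start} we may choose such a pair with $\mu$ maximal, and $\mu$ is not dominant. Choose a simple root $\alpha$ with $\langle\mu,\alpha^\vee\rangle=rl+b<0$, so that $r<0$.

For $0\ne\xi\in\N\Phi^+$, the weight space of $\Ext^j_{B_1}(V,\mu)$ of weight $-l\xi$ is $E^j(\mu+l\xi)$. It vanishes by \eqref{E:d1} and the maximality of $\mu$. Since $U$ lowers weights, \emph{every vector in $E^j(\mu)$ is $U$-invariant}. If $b=l-1$, then $E^j(\mu)\cong Q^j(\mu)$ by \eqref{E:Shapiro}, contrary to Lemma \ref{L:sl2}(b).

So $b\ne l-1$ and $\mu=\mu_r$. If $i>r$ and $(m,\mu_i)$ is odd, then $E^m(\mu_i)=0$ by maximality. By \eqref{E:LES}, the map $Q^{m-1}(\mu_{i-1})\to Q^m(\mu_i)$ is then surjective. Compose these maps for $r<i\le -r$ and apply \eqref{E:sym}. For every odd pair $(m,\mu_r)$ we obtain
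$$\dim Q^m(\mu_r)=\dim Q^m(\mu_{-r})\le\dim Q^{m-2|r|}(\mu_r).$$
There is no cohomology in negative degrees, so iteration gives $Q^m(\mu_r)=0$.

In particular $Q^j(\mu_r)=0$, and \eqref{E:LES} embeds $E^j(\mu)$ in $Q^j(\mu_{r-1})$. The image consists of $U$-invariant vectors. Since $r-1<0$, this again contradicts Lemma \ref{L:sl2}(b).
\end{proof}

\section{Kostant's Theorem}\label{S:Kostant}

\subsection{} Parity allows us to recover the cohomology from its Euler character and from the sequences \eqref{E:LES}. Put
$$E_\mu=\sum_j\dim \opH^j(U_1,L(\lambda)^*)_{-\mu}\,t^j,\qquad \ell_\lambda(w)=|\{\beta\in\Phi^+_\lambda:w\beta<0\}|.$$

\begin{thm}\label{T:Kostant} Let $\lambda$ be minimal, in either the modular or the quantum case.
\begin{itemize}
\item[(a)] The character of the total cohomology is
$$\sum_j\ch\opH^j(U_1,L(\lambda)^*)=\frac{\sum_{w\in W}(-1)^{\ell_\lambda(w)}e^{-w\cdot\lambda}}{\prod_{\beta\in\Phi^+}(1-e^{l\beta})}.$$
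\item[(b)] We have $E_\lambda=1$. We have $E_\mu=0$ if $\mu\not\le\lambda$, or if $\mu\ne\lambda$ is dominant.
\item[(c)] Let $\alpha$ be simple and $\langle\mu,\alpha^\vee\rangle=-al+b$, with $a\ge1$ and $0\le b<l$. Put $c=l-1-b$. Then
$$E_\mu=\begin{cases}E_{\mu+al\alpha}&\text{if }c=0,\\ E_{\mu+al\alpha}+t\,\big(E_{\mu+c\alpha}-E_{\mu+(al+c)\alpha}\big)&\text{if }c>0.\end{cases}$$
\end{itemize}
Statements {\rm(b)} and {\rm(c)} determine every $E_\mu$.
\end{thm}

\begin{proof} (a) Each weight space of the normalized bar complex is finite dimensional. The Euler character of this complex is
\begin{equation}\label{E:Euler}
\ch V^*\prod_{\beta\in\Phi^+}\frac{1-e^\beta}{1-e^{l\beta}}=\frac{\sum_{w}(-1)^{\ell(w)}e^{-w\cdot\lambda}}{\prod_{\beta\in\Phi^+}(1-e^{l\beta})}.
\end{equation}
By Theorem \ref{T:parity}, we get the total character by multiplying the coefficient of $e^{-\mu}$ by $(-1)^{\delta(\lambda)-\delta(\mu)}$. This sign depends only on $\mu$ modulo $l\Z\Phi$, by \eqref{E:d1}. For $\mu=w\cdot\lambda$ it equals $(-1)^{\ell(w)-\ell_\lambda(w)}$, by \eqref{E:d2}.

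(b) This is Lemma \ref{L:start}.

(c) The case $c=0$ follows from Lemma \ref{L:sl2}(a), because then $Z(\mu)=S(\mu)$. Let $c>0$, so that $\mu=\mu_{-a}$. Theorem \ref{T:parity}, the sequence \eqref{E:LES} and induction on $j$ show that $Q^j(\mu_i)=0$ for all odd pairs $(j,\mu_i)$. For the remaining pairs, the outer terms of \eqref{E:LES} therefore vanish. Writing $Q_i=\sum_j\dim Q^j(\mu_i)t^j$, we obtain $E_{\mu_i}=Q_i-tQ_{i-1}$. Hence
$$E_{\mu_i}-tE_{\mu_{i+1}}=(1+t^2)Q_i-t(Q_{i-1}+Q_{i+1}).$$
By \eqref{E:sym}, the right hand side is unchanged when $i$ is replaced by $-i$. Take $i=a$, and note that $\mu_{1-a}=\mu+c\alpha$, $\mu_a=\mu+al\alpha$ and $\mu_{a+1}=\mu+(al+c)\alpha$.

Finally, (c) expresses $E_\mu$, for any nondominant $\mu$, in terms of higher weights.
\end{proof}

When $\Phi^+_\lambda$ is empty, the numerator in (a) is Kostant's character. The theorem also computes $\opH^j(B_1,\nu)$ as a $T$-module for every $\nu\in X$: take $\lambda=0$, and recall that the weight space of weight $l\xi$ is $E^j(\nu-l\xi)$. Since the recursion depends only on $\Phi$, $l$ and $\lambda$, we have the following consequence.

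\begin{cor} Let $l=p$ be odd, with $p\neq3$ in type $G_2$. For minimal $\lambda$ and every $j$, the character of $\opH^j(U_1,L(\lambda)^*)$ is the same in the modular and quantum cases.
\end{cor}

\section{Enveloping Algebras}\label{S:lower}

\subsection{} In this section $l$ is odd and $\lambda=0$. Let $\cU$ be the universal enveloping algebra of $\fu$ in the modular case, and $\cU_\zeta(\fu)$ in the quantum case. The $l$th powers $z_\beta$ of the root vectors generate a central polynomial subalgebra. Over it, $\cU$ is free on the PBW monomials with exponents less than $l$. The quotient $u=\cU/(z_\beta)$ is the algebra whose cohomology is $\opH^\bullet(U_1,k)$; see \cite[\S6.2]{UGA2} for the quantum case.

Let $W_0$ be the group generated by the reflections in the roots of $\Phi_0^+$. Stabilizers in $W_l$ are generated by reflections, so $W_0=\{y\in W:y\cdot0\in l\Z\Phi\}$.

\begin{thm}\label{T:lower} We have $\dim\opH^\bullet(\cU,k)\ge 2^{|\Phi_0^+|}\,[W:W_0]$. For $\mathfrak{sl}_n$ this is at least $2^{n(n-l)/2l}$.
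\end{thm}

\begin{proof} Fix $w\in W$, and let $c$ be the class of $-w\cdot0$ in $\Z\Phi/l\Z\Phi$. There are $[W:W_0]$ such classes. A subscript $c$ denotes the part of a module or character with weights in $c$. Put
$$\chi=\sum_{y\in W}(-1)^{\ell(y)}e^{-y\cdot0},\qquad D=\prod_{\beta\in\Phi^+}(1-e^{l\beta}).$$
By Theorem \ref{T:parity} and \eqref{E:Euler}, $\ch\opH^\bullet(u,k)_c=\pm\chi_c/D$.

Consider the algebra $\cB=(\cU\otimes\cU)/(z_\beta\otimes1+1\otimes z_\beta)$. It is graded by total weight. It is also bigraded by the weights of the two factors modulo $l\Z\Phi$. It is free over the normal subalgebra $\cU\otimes1$, with quotient $u$. The Lyndon--Hochschild--Serre spectral sequence gives the coefficientwise inequality
\begin{equation}\label{E:LHS}
\ch\opH^\bullet(\cB,k)_{(c,c)}\le\ch\opH^\bullet(\cU,k)_c\cdot\ch\opH^\bullet(u,k)_c .
\end{equation}

The flip of the two factors is an involution $\tau$ of $\cB$. By its trace on a space we mean the dimension of the $+1$ eigenspace minus that of the $-1$ eigenspace. The algebra $\cB$ has the basis $z^am\otimes m'$, where $z^a$ is a monomial in the $z_\beta$ and $m,m'$ are restricted PBW monomials. We have $\tau(z^am\otimes m')=(-1)^{|a|}z^am'\otimes m$. Let $\psi(e^\gamma)=e^{2\gamma}$. The graded trace of $\tau$ on the graded dual of $\cB$ is therefore
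$$\psi(D/\chi)\prod_{\beta\in\Phi^+}(1+e^{l\beta})^{-1}=D/\psi(\chi).$$
The alternating trace on the normalized bar complex is the inverse series $\psi(\chi)/D$. Only bidegrees of the form $(c',c')$ contribute. Since $l$ is odd, the contribution of $(c,c)$ is $\psi(\chi_c)/D$. The coefficients of this series are bounded in absolute value by those of the left hand side of \eqref{E:LHS}.

Specialize $e^\gamma$ to $x^{\hgt\gamma}$, with $0<x<1$, and cancel $D$. This gives
$$|\chi_c(x^2)|\le\dim\opH^\bullet(\cU,k)_c\cdot|\chi_c(x)|.$$
Up to a sign and a power of $x$, we have $\chi_c(x)=\sum_{y\in W_0}\det(y)\,x^{-\langle y\rho,w^{-1}\rho^\vee\rangle}$. Both $\rho$ and $w^{-1}\rho^\vee$ are regular for $W_0$. As in the proof of Weyl's dimension formula, the sum vanishes at $x=1$ to order exactly $|\Phi_0^+|$. Letting $x\to1$ gives $\dim\opH^\bullet(\cU,k)_c\ge2^{|\Phi_0^+|}$. Now sum over $c$.

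For $\mathfrak{sl}_n$, the number $|\Phi_0^+|$ counts the pairs $i<j$ with $i\equiv j \pmod l$. By convexity it is at least $n(n-l)/2l$.
\end{proof}

\section{May's Conjecture}\label{S:May}

\subsection{} From now on $G=SL_n$ and $p=2$, and we work over $\F_2$. Let $x=(x_{ij})$ be the generic strictly upper triangular matrix, so $x_{ij}=0$ for $i\ge j$. The variable $x_{ij}$ has degree $1$ and weight $\varepsilon_i-\varepsilon_j$, and the differential of $\cR=\cR_n$ is the derivation with $dx=x^2$. For a $U_1$-module $M$, the complex $\cR\otimes M$ with $dv=\sum x_{ij}\otimes e_{ji}v$ $(v\in M)$ computes $\opH^\bullet(U_1,M)$. For trivial coefficients it also computes the product \cite{May2,Pr}. Write $H$ for the cohomology ring of $\cR$, and $H^j_\gamma$ for its part of degree $j$ and weight $\gamma$.

For subsets $S,T\subseteq\{1,\dots,n\}$ of equal size, let $[S|T]$ be the minor of $x$ with rows $S$ and columns $T$. Expansion of a bordered determinant gives
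\begin{equation}\label{E:dminor}
d[S|T]=\sum_{m\notin S\cup T}[S\cup\{m\}\,|\,T\cup\{m\}].
\end{equation}
Call $[S|T]$ an \emph{interval minor} if $S$ and $T$ are disjoint and their union is an interval $I$. Such a minor is a cycle, since each term of \eqref{E:dminor} has a zero row or column. The squares $b_{ij}=x_{ij}^2$ are also cycles.

An interval minor is zero if some initial segment of $I$ has more elements in $T$ than in $S$. If a proper nonempty initial segment has equally many, the minor is the product of the interval minors on that segment and on its complement. In the remaining case we call it \emph{irreducible}. The irreducible interval minors are May's classes $h_i(S')$, in the form given in \cite{Lin}.

\begin{thm}\label{T:May}
The irreducible interval minors and the squares $b_{ij}$ with $j-i\ge2$ form a minimal set of generators of the ring $H$.
\end{thm}

Since $\cR_\infty$ is the union of the $\cR_n$, the same statement follows for the $E_2$-term of the May spectral sequence. The proof occupies the rest of this section.

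\subsection{} We first record two consequences of Theorem \ref{T:parity}. Write $|\gamma|^2=\sum\gamma_i^2$.

\begin{lem}\label{L:par2} If $\lambda$ is minimal and $\opH^j(U_1,L(\lambda)^*)_\gamma\ne0$, then $j\equiv\hgt(\gamma+\lambda)\pmod 2$. If $H^j_\gamma\neq0$, then $j\equiv\hgt\gamma\equiv|\gamma|^2/2\pmod 2$.
\end{lem}

\begin{proof} For $l=2$ we have $2\delta(\mu)=\langle\mu+\rho,2\rho^\vee\rangle-|\Phi^+|+|\Phi_\mu^+|$, and $|\Phi^+_\mu|$ is constant on linkage classes. By Lemma \ref{L:start}, $\delta(\lambda)-\delta(-\gamma)=\hgt(\gamma+\lambda)$, so Theorem \ref{T:parity} gives the first statement. If $\lambda=0$, then $\rho-\gamma\in W\rho+2\Z\Phi$. Hence $|\rho-\gamma|^2-|\rho|^2=|\gamma|^2-2\hgt\gamma$ is divisible by $4$.
\end{proof}

\begin{lem}\label{L:column}
A cycle of $\cR_m$ which is homogeneous of degree two in the variables $x_{1m},\dots,x_{m-1,m}$ is cohomologous to $\sum_ib_{im}g_i$ for some cycles $g_i\in\cR_{m-1}$.
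\end{lem}

\begin{proof} We may assume $m\ge3$. These variables span the natural module $N$ of $SL_{m-1}$. The polynomials of degree two in them form the subcomplex $\cR_{m-1}\otimes S^2N$ of $\cR_m$, which is a direct summand. There is an exact sequence of complexes
$$0\to\bigoplus_i b_{im}\cR_{m-1}\to\cR_{m-1}\otimes S^2N\to\cR_{m-1}\otimes\Lambda^2N\to0 .$$
Give all three terms the degrees and weights inherited from $\cR_m$. By Lemma \ref{L:par2}, degree and height have the same parity in the cohomology of the middle term. The module $\Lambda^2N$ is minuscule or trivial. Its lowest weight vector $x_{m-2,m}x_{m-1,m}$ has degree $2$ and height $3$. By the same lemma, degree and height have opposite parity in the cohomology of the last term. So the second map is zero in cohomology, and the first is surjective in cohomology.
\end{proof}

The automorphism $x_{ij}\mapsto x_{n+1-j,\,n+1-i}$ gives the analogous statement for the first row.

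\subsection{} Let $A\subseteq H$ be the subring generated by all squares $b_{ij}$ and all interval minors. Fix a simple root $\alpha=\varepsilon_m-\varepsilon_{m+1}$, put $y=x_{m,m+1}$, and let $\overline H$ be the cohomology of $\cR/y\cR$. There are exact sequences
\begin{equation}\label{E:Gysin}
H^{j-1}_{\gamma-\alpha}\xrightarrow{\ y\ }H^j_\gamma\xrightarrow{\ r\ }\overline H{}^j_\gamma\xrightarrow{\ \partial\ }H^j_{\gamma-\alpha}\xrightarrow{\ y\ }H^{j+1}_\gamma ,
\end{equation}
in which $\partial(r(z)v)=z\,\partial(v)$. The transposition $s=(m,m+1)$ acts on $\cR/y\cR$ by $x_{ij}\mapsto x_{s(i)s(j)}$. This commutes with $d$, so $s$ is a ring automorphism of $\overline H$.

\begin{lem}\label{L:reflect}
Assume that $A=H$ for all smaller values of $n$, and let $z\in A$ have weight $\gamma$. If $\langle\gamma,\alpha^\vee\rangle$ is even, then $sr(z)\in r(A)$. If $\langle\gamma,\alpha^\vee\rangle$ is odd, then $\partial sr(z)\in A$.
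\end{lem}

\begin{proof} Call an interval minor \emph{unbalanced} if its interval ends at $m$ or starts at $m+1$. Call all other interval minors, and all squares $b_{ij}$, \emph{balanced}. We claim that $A$ is spanned by products with at most one unbalanced factor. If two intervals end at $m$, then by Lemma \ref{L:column} and our assumption, the product of the two minors is a polynomial in squares and in interval minors with indices less than $m$. These are balanced. Two intervals starting at $m+1$ are treated symmetrically. If one interval ends at $m$ and another starts at $m+1$, the product is a single balanced interval minor. This proves the claim.

The weight of a balanced element pairs evenly with $\alpha^\vee$, and that of an unbalanced minor pairs oddly. For balanced elements we have $sr(b_{ij})=r(b_{s(i)s(j)})$ and $sr[S|T]=r[sS|sT]$, where $[sS|sT]$ is again an interval minor. This proves the first assertion.

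In the odd case we may take $z=z_0[S|T]$, where $z_0$ is a product of balanced elements and $[S|T]\ne0$ is unbalanced. Write $sr(z_0)=r(z_0')$ with $z_0'\in A$. Suppose that the interval ends at $m$, so that $m\in T$. Only the index $m$ contributes when \eqref{E:dminor} is applied to $[S|sT]$, and
$$d[S|sT]=[S\cup\{m\}\,|\,T\cup\{m+1\}]=y\,[S|T].$$
Thus $\partial sr[S|T]=[S|T]$. If the interval starts at $m+1$, the same conclusion follows from $d[sS|T]=y[S|T]$. In both cases $\partial sr(z)=z_0'[S|T]\in A$.
\end{proof}

\subsection{} We now prove Theorem \ref{T:May}. We show that $H^j_\gamma\subseteq A$ by induction on $n$ and then on $\hgt\gamma$. Let $0\ne z\in H^j_\gamma$ with $\gamma\ne0$. Since $\gamma\in\N\Phi^+$, there is a simple root $\alpha$ with $a=\langle\gamma,\alpha^\vee\rangle>0$.

Suppose that $a$ is even. The class $\partial sr(z)$ has degree $j$ and weight $\gamma-(a+1)\alpha$, so it is zero by the height parity in Lemma \ref{L:par2}. Hence $sr(z)=r(z')$ for some $z'$ of weight $\gamma-a\alpha$, and $z'\in A$ by induction. By Lemma \ref{L:reflect}, $r(z)=sr(z')=r(z'')$ for some $z''\in A$ of weight $\gamma$. Then $z-z''$ lies in $yH^{j-1}_{\gamma-\alpha}$, which is contained in $A$ by induction.

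Suppose that $a$ is odd. Then $|\gamma+\alpha|^2/2=|\gamma|^2/2+a+1\equiv j \pmod 2$. So $yz\in H^{j+1}_{\gamma+\alpha}=0$ by Lemma \ref{L:par2}, and $z=\partial v$ for some $v\in\overline H{}^j_{\gamma+\alpha}$. The class $sv$ has weight $\gamma'=\gamma-(a+1)\alpha$. The class $\partial sv$ has degree $j$ and weight $\gamma-(a+2)\alpha$, so it is zero by height parity. Hence $sv=r(z')$ with $z'\in H^j_{\gamma'}$, and $z'\in A$ by induction. Since $\langle\gamma',\alpha^\vee\rangle$ is odd, Lemma \ref{L:reflect} gives $z=\partial sr(z')\in A$.

Thus $A=H$. As $b_{i,i+1}$ is the square of an irreducible interval minor, the listed classes generate $H$.

It remains to prove minimality. A monomial of degree $j$ and weight $\gamma$ satisfies $\sum|\gamma_i|\le2j$, and the inequality is strict for every monomial occurring in a boundary. Equality holds for the listed classes, so they are nonzero. Their weights are distinct. If a product of listed classes has the degree and weight of an irreducible minor $[S|T]$, then no cancellation occurs among the weights of the factors. The factors must then be interval minors on disjoint intervals covering $S\cup T$, so there is only one factor. Finally, a product of two generators of degree one has height $2$, while $b_{ij}$ has height at least $4$ when $j-i\ge2$. \qed

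\section{Standard Monomials}\label{S:basis}

\subsection{} A \emph{path} is a function $\pi:\{0,\dots,n\}\to\N$ with $\pi(0)=\pi(n)=0$ and $|\pi(m)-\pi(m-1)|\le1$ for all $m$. Its $m$th step is a rise, a fall or a horizontal edge. Put $[\pi]=[S|T]$, where $S$ is the set of rises and $T$ the set of falls. A \emph{nest} is a finite, possibly empty, sequence $\pi_1\ge\pi_2\ge\cdots$ of nonzero paths. Its monomial is $\prod_a[\pi_a]$, and its degree and weight are those of this monomial. A nest is \emph{even} if each horizontal edge of positive height lies on an even number of its paths.

\begin{thm}\label{T:basis}
The space $H^j_\gamma$ has a basis indexed by the even nests of degree $j$ and weight $\gamma$.
\end{thm}

We will filter $\cR$ so that the monomials of the even nests are the leading terms of this basis.

\subsection{} Form the $n\times2n$ matrix whose column $2m-1$ is the $m$th column of $x$, and whose column $2m$ is the $m$th standard basis vector. It is the general reduced row echelon matrix with pivots $2,4,\dots,2n$. So $\cR$ is the coordinate ring of a Schubert cell in a Grassmannian.

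Encode a set $I$ of $n$ columns by the function $\eta(i)=\lfloor i/2\rfloor-|I\cap[1,i]|$ on $\{0,\dots,2n\}$, and let $p_\eta$ be the corresponding maximal minor. Then $p_0=1$, and $p_\eta=0$ unless $\eta\ge0$. In general $p_\eta=[S|T]$, where
$$T=\{m:\eta(2m-1)<\eta(2m-2)\},\qquad S=\{m:\eta(2m)>\eta(2m-1)\}.$$
For $\eta\ge0$, the function $m\mapsto\eta(2m)$ is a path. Color its horizontal step $m$ \emph{white} if $m\notin S\cup T$, and \emph{black} if $m\in S\cap T$. The functions $\eta\ge0$ then correspond to the paths with colored horizontal steps in which all horizontal steps of height zero are white. By \eqref{E:dminor}, $dp_\eta$ is the sum of the minors obtained by changing one white step of positive height to black.

We use three classical facts \cite[Chapters 4, 5]{BV}, \cite[\S8.1]{Fu}.
\begin{itemize}
\item[(S1)] The \emph{standard monomials} $p_{\eta_1}\cdots p_{\eta_r}$, with $\eta_1\ge\dots\ge\eta_r\ge0$ and all $\eta_a\ne0$, form a basis of $\cR$.
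\item[(S2)] For incomparable $\eta,\eta'$, the product $p_\eta p_{\eta'}$ is a sum of products $p_\theta p_{\theta'}$ with $\theta\ge\max(\eta,\eta')$ and $\theta+\theta'=\eta+\eta'$.
\item[(S3)] (Sylvester's identity.) Given two column sets $I,I'$ and a subset $J'\subseteq I'$, the product of the two minors is the sum of the products obtained by exchanging $J'$ with each subset of $I$ of the same size. Minors with a repeated column are zero.
\end{itemize}

For any product of minors $p_{\eta_a}$ put $\Lambda_m=\sum_a\eta_a(2m)^2$ and $\Lambda=\sum_m\Lambda_m$. Applying (S2) does not decrease any $\Lambda_m$. It strictly increases $\sum_{a,i}\eta_a(i)^2$, so repeated application terminates. Hence \emph{every product is a sum of standard monomials for which each $\Lambda_m$ is at least as large as for that product}. Let $F^N$ be the span of the standard monomials with $\Lambda\ge N$. Since recoloring does not change $\Lambda$, we have $dF^N\subseteq F^N$.

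\begin{lem}\label{L:swap}
Suppose that two factors of a product with $\Lambda=N$ run along the same horizontal edge. Exchanging their colors on that edge does not change the product modulo $F^{N+1}$.
\end{lem}

\begin{proof} Suppose first that two factors satisfy $\eta(2m)=\eta'(2m)$, and exchange their columns to the right of $2m$. This preserves every $\Lambda_i$. So the difference between the old and new products is a sum of standard monomials in which no $\Lambda_i$ is smaller.

Now apply (S3) with $J'=I'\cap[2m+1,2n]$. One term is the new product. In every other term, the two heights at $2m$ become $\eta(2m)+e$ and $\eta(2m)-e$ for some $e\ge1$. So the same difference is a sum of standard monomials in which $\Lambda_m$ is strictly larger. By (S1), it lies in $F^{N+1}$.

Exchanging the colors on step $m$ is the composite of two such operations, at $2m-2$ and at $2m$.
\end{proof}

\subsection{} We now prove Theorem \ref{T:basis}. The underlying paths of a standard monomial form a nest. Conversely, a coloring of a nest is standard exactly when, on each horizontal edge, the white paths precede the black ones. So a standard monomial is given by a nest together with the number of black paths on each horizontal edge $e$ of positive height. Let $n_e$ be the total number of paths on $e$. By Lemma \ref{L:swap}, the associated graded complex of $\cR$ is
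$$\bigoplus_{\text{nests}}\ \bigotimes_e\ \F_2[w_e,b_e]_{n_e},\qquad d=\sum_eb_e\frac{\partial}{\partial w_e}.$$
The cohomology of the factor indexed by $e$ is zero if $n_e$ is odd, and is spanned by $w_e^{n_e}$ if $n_e$ is even. The first page of the spectral sequence of the filtration therefore has the monomials of the even nests as a basis. The filtration is finite in each weight. To see that the spectral sequence collapses, it suffices to show that an even nest of degree $j$ and weight $\gamma$ satisfies $2j\equiv|\gamma|^2\pmod 4$.

Fix a step $m$. For $i\ge1$, let $c_i$ and $c_i'$ be the numbers of paths of height at least $i$ before and after the step. Put $M_i=\max(c_i,c_i')$ and $m_i=\min(c_i,c_i')$. The number of rises at this step is $r_m=\sum(M_i-c_i)$, and $\gamma_m=\sum(c_i'-c_i)$. The number of paths on the horizontal edge of height $i$ is $m_i-M_{i+1}$, which is even. It follows that $\gamma_m\equiv M_1\pmod 2$, and that
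$$\sum_i(c_i^2+c_i'^2)=\sum_i(M_i^2+m_i^2)\equiv2\sum_iM_i^2-M_1^2\equiv2\sum_iM_i-\gamma_m^2\pmod4 .$$
Since $2c_i\equiv2c_i^2\pmod 4$, we get
$$2r_m\equiv\gamma_m^2+\sum_ic_i'^2-\sum_ic_i^2\pmod 4.$$
When we sum over $m$, the last two terms telescope to zero. As $j=\sum r_m$, the congruence follows. \qed

\subsection{} Let $\mathcal Y$ be the reduced variety of strictly upper triangular $n\times n$ matrices of square zero. Boundaries in $\cR$ vanish on $\mathcal Y$, so restriction of functions defines a ring homomorphism $H\to\F_2[\mathcal Y]$.

\begin{thm}\label{T:reduced}
The ring $H$ has no nonzero nilpotent elements. Restriction identifies it with the subring of $\F_2[\mathcal Y]$ generated by the squares $x_{ij}^2$ and the interval minors.
\end{thm}

\begin{proof} Squaring is additive and doubles degrees and weights. It therefore suffices to show that a nonzero class in $H^j_\gamma$ has nonzero square. By the collapse just proved, such a class is represented by a cycle $z\in F^N$ which is congruent modulo $F^{N+1}$ to a nonempty sum of monomials of distinct even nests with $\Lambda=N$. The square of a standard monomial is standard, with twice the value of $\Lambda$. So $z^2$ is congruent modulo $F^{2N+1}$ to the sum of the monomials of the doubled nests. These nests are even and distinct. Using the collapse once more, we see that $z^2$ is not a boundary.

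Suppose that a cycle $z$ vanishes on $\mathcal Y$. By the Nullstellensatz, $z^e=\sum f_{ij}\,dx_{ij}$ for some $e\ge1$ and $f_{ij}\in\cR$. Then
$$z^{2e}=d\Big(\sum f_{ij}^2\,x_{ij}\,dx_{ij}\Big).$$
So the class of $z$ is nilpotent, and hence zero. Thus restriction is injective, and Theorem \ref{T:May} identifies its image.
\end{proof}

Passing to the limit in $n$ shows that the $E_2$-term of the May spectral sequence is reduced. A polynomial relation among May's generators holds in that ring if and only if it holds on all strictly upper triangular matrices of square zero over $\overline{\F}_2$.

\begin{thebibliography}{BNPP}

\bibitem[AJ]{AJ} H. H. Andersen, J. C. Jantzen, \emph{Cohomology of induced representations for algebraic groups}, Math. Ann. 269 (1984), 487--525.

\bibitem[APW]{APW} H. H. Andersen, P. Polo, K. Wen, \emph{Injective modules for quantum algebras}, Amer. J. Math. 114 (1992), 571--604.

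\bibitem[Be]{Be} C. P. Bendel, \emph{Cohomology of algebraic groups, Lie algebras, and finite groups of Lie type}, arXiv:2209.01140.

\bibitem[BNP]{BNP} C. P. Bendel, D. K. Nakano, C. Pillen, \emph{Third cohomology for Frobenius kernels and related structures}, arXiv:1410.2322.

\bibitem[BNPP]{BNPP} C. P. Bendel, D. K. Nakano, B. J. Parshall, C. Pillen, \emph{Cohomology for quantum groups via the geometry of the nullcone}, Mem. Amer. Math. Soc. 229 (2014).

\bibitem[BV]{BV} W. Bruns, U. Vetter, \emph{Determinantal rings}, Lecture Notes in Math. 1327, Springer, 1988.

\bibitem[CG]{CG} G. Chinta, P. E. Gunnells, \emph{Constructing Weyl group multiple Dirichlet series}, J. Amer. Math. Soc. 23 (2010), 189--215.

\bibitem[CPS]{CPS} E. Cline, B. Parshall, L. Scott, \emph{Infinitesimal Kazhdan--Lusztig theories}, Contemp. Math. 139 (1992), 43--73.

\bibitem[Dem]{Dem} M. Demazure, \emph{A very simple proof of Bott's theorem}, Invent. Math. 33 (1976), 271--272.

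\bibitem[DNN]{DNN} C. M. Drupieski, D. K. Nakano, N. V. Ngo, \emph{Cohomology for infinitesimal unipotent algebraic and quantum groups}, Transform. Groups 17 (2012), 393--416.

\bibitem[FP]{FP} E. M. Friedlander, B. J. Parshall, \emph{Cohomology of infinitesimal and discrete groups}, Math. Ann. 273 (1986), 353--374.

\bibitem[Fu]{Fu} W. Fulton, \emph{Young tableaux}, Cambridge University Press, 1997.

\bibitem[GK]{GK} V. Ginzburg, S. Kumar, \emph{Cohomology of quantum groups at roots of unity}, Duke Math. J. 69 (1993), 179--198.

\bibitem[Jan]{Jan} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[Ko]{Ko} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. 74 (1961), 329--387.

\bibitem[Lin]{Lin} W. Lin, \emph{On the May spectral sequence at the prime 2}, preprint, 2020.

\bibitem[May1]{May1} J. P. May, \emph{The cohomology of restricted Lie algebras and of Hopf algebras; application to the Steenrod algebra}, Ph.D. thesis, Princeton University, 1964.

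\bibitem[May2]{May2} J. P. May, \emph{The cohomology of restricted Lie algebras and of Hopf algebras}, J. Algebra 3 (1966), 123--146.

\bibitem[PT]{PT} P. Polo, J. Tilouine, \emph{Bernstein--Gelfand--Gelfand complexes and cohomology of nilpotent groups over $\Z_{(p)}$ for representations with $p$-small weights}, Ast\'erisque 280 (2002), 97--135.

\bibitem[Pr]{Pr} S. B. Priddy, \emph{Koszul resolutions}, Trans. Amer. Math. Soc. 152 (1970), 39--60.

\bibitem[SW]{SW} W. Sawin, I. Whitehead, \emph{Functional equations of axiomatic multiple Dirichlet series, Weyl groupoids, and quantum algebra}, preprint, 2025.

\bibitem[UGA1]{UGA1} University of Georgia VIGRE Algebra Group, \emph{On Kostant's theorem for Lie algebra cohomology}, Contemp. Math. 478 (2009), 39--60.

\bibitem[UGA2]{UGA2} University of Georgia VIGRE Algebra Group, \emph{Cohomology of quantum groups: An analog of Kostant's Theorem}, arXiv preprint, 2008.

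\bibitem[Wa]{Wa} M. E. Walker, \emph{Total Betti numbers of modules of finite projective dimension}, Ann. of Math. 186 (2017), 641--646.

\end{thebibliography}

\end{document}
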